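# Isogenous fibres and the Zilber–Pink conjecture for rational curves in $Y(1)^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Zilber–Pink conjecture for every rational curve over $\overline{\mathbb Q}$ in $Y(1)^n$, for every $n$. More generally, we prove it for every curve whose Jacobian has finite Mordell–Weil group over a field of definition. The main step is a polynomial lower bound for the Galois orbit of a point at which a single isogeny relation holds. We also show that the uniform $abc$ conjecture implies the Zilber–Pink conjecture for all curves over $\overline{\mathbb Q}$ in $Y(1)^n$.

## 1. Introduction

Pazuki [Paz] proved that elliptic curves over $\overline{\mathbb Q}$ linked by an isogeny of degree $N$ satisfy
$$|h(j_1)-h(j_2)|\le 12\log N+9.204. \tag{1}$$
Inequalities of this kind are a basic tool for deciding when two families of elliptic curves can have isogenous fibres.

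Let $\Phi_N$ be the $N$-th modular polynomial. The *special subvarieties* of $Y(1)^n=\mathbb A^n$ are the components of loci defined by equations $\Phi_N(x_i,x_j)=0$ with $i\ne j$, and equations $x_i=s$ with $s$ a singular modulus.

**Conjecture (Zilber–Pink).** Let $C\subset Y(1)^n$ be an irreducible curve over $\overline{\mathbb Q}$ contained in no proper special subvariety. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.

### Previous results

Habegger and Pila [HP1, Theorem 2] settled the special subvarieties that involve a singular modulus. What remains are points satisfying two isogeny relations. These have been treated in the following cases.

* $C$ is *asymmetric*: at most one pair of coordinates has the same positive degree (Habegger–Pila [HP1]).
* The closure of $C$ contains $(\infty,\dots,\infty)$ (Daw–Orr [DO]), or a boundary point whose finite coordinates are singular moduli (Papas [Pa1]). See also [DOP].
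* The two relations share a coordinate (Papas [Pa2]). This settles $n=3$.

For $n\geq4$, the case of disjoint relations $\Phi_M(x_1,x_2)=\Phi_N(x_3,x_4)=0$ remained open. For example, the results above do not cover
$$t\mapsto\Big(\frac1t,\ \frac1{t-2},\ \frac1{t-4},\ \frac1{t-6}\Big).$$

The obstacle is a height bound. Habegger [Ha] proved $h(P)\ll\log 3N$ for the points of a plane curve on $\Phi_N=0$, provided that the two coordinates have different degrees. He conjectured such a bound for every non-special curve. When the degrees are equal, (1) gives no upper bound for the height, and the $G$-function bounds cited above concern points satisfying two relations. For one relation, Cadoret and Tamagawa [CT] show that the degrees of the points tend to infinity, but give no rate.

### New results

Let $X$ be a smooth projective geometrically connected curve over a number field $k$, and let $x,y\in k(X)$ have polar divisors $(x)_\infty$ and $(y)_\infty$. Fix an ample height $h\ge1$ on $X$ and put $\deg P=[k(P):\mathbb Q]$.

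* The pair $(x,y)$ is *non-modular* if $\Phi_N(x,y)\neq0$ in $k(X)$ for all $N$.
* It is *exceptional* if $\deg x=\deg y>0$ and $(x)_\infty-(y)_\infty$ has infinite order in $\operatorname{Jac}X$.
* An *isogeny point* is a point $P\in X(\overline{\mathbb Q})$ at which $x(P)$ and $y(P)$ are $j$-invariants of isogenous elliptic curves. We write $N(P)$ for the least degree of an isogeny between them.

**Theorem A.** There is an absolute constant $\kappa$ such that, if $(x,y)$ is non-modular and not exceptional, then every isogeny point satisfies
$$h(P)+N(P)\ll(\deg P)^\kappa .$$
The implied constant is independent of $P$.

**Theorem B.** Let $C$ be as in the Conjecture, and suppose that at most one pair $(x_i,x_j)$, $i<j$, is exceptional on its smooth projective model $X$. Then the Conjecture holds for $C$. In particular, it holds

1. for every rational curve;
2. for every curve defined over a number field $k$ with $(\operatorname{Jac}X)(k)$ finite.

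Theorem B contains the asymmetric case. Combined with [Pa2], its proof gives the Conjecture unless $C$ has two *disjoint* exceptional pairs. I cannot treat that remaining case unconditionally, but it follows from a standard conjecture.

**Theorem C.** Assume the uniform $abc$ conjecture for number fields, stated in §7. Then every non-modular pair satisfies $h(P)\ll(\log 3N(P))^\kappa$ at all isogeny points, and the Conjecture holds for every $C$ and every $n$.

This bound is Habegger's conjectured bound for isogeny points, up to the power of the logarithm.

### The idea

Up to its constant, (1) is the product formula for one algebraic number $u(\varphi)$, a ratio of discriminants attached to the isogeny. We keep the local estimates instead of summing them.

If $(x)_\infty-(y)_\infty$ has finite order $m$, a fixed function $f$ on $X$ has nearly the same size as $u(\varphi)^m$ at every place. So $\beta=u(\varphi)^m/f(P)$ has height $O(\log 3N)$, however large $h(P)$ is. On the other hand, a point of large height must be close to a pole of $x$ at some places. There $\beta$ yields very good approximations to integers or to ratios of periods, and Diophantine inequalities bound the proximity.

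The use of linear forms in logarithms near a pole is inspired by the proofs of André's theorem in [An, Kü, BMZ].

## 2. Conventions and cited results

Implied constants never depend on $P$ or on the isogeny. The letter $\kappa$ denotes an absolute constant, which may increase from line to line. We enlarge $k$ and discard finitely many points when convenient.

**Places.** A *place* of a number field $K$ means an embedding $v:K\to\mathbb C_p$ with $p\le\infty$, where $\mathbb C_\infty=\mathbb C$. In every sum $\sum_v$, each place has weight $1/[K:\mathbb Q]$. Thus the places above each $p$ have total weight $1$, and $h(\alpha)=\sum_v\log^+|\alpha|_v$. For $\alpha\neq0$, Liouville's inequality states
$$-\log|\alpha|_v\le[\mathbb Q(\alpha):\mathbb Q]\,h(\alpha).$$
Computations at $v$ take place on the conjugate of $X$ determined by $v$. For each $p$ there are finitely many such conjugates.

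A *bounded family* is a family of real numbers $\gamma_p\geq0$, almost all zero. We write $O_v(1)$ for a quantity bounded in absolute value by such a family.

**Weil functions** [La, Ch. 10]. A divisor $Z$ on $X$ has Weil functions $\lambda_{Z,v}$, defined up to $O_v(1)$ and additive in $Z$. Their sum over $v$ is a height $h_Z$. For $Z=\operatorname{div}g$ they are $-\log|g|_v$, and for $Z=(g)_\infty$ they are $\log^+|g|_v$. For effective $Z$ we take them nonnegative. For two disjoint effective divisors their minimum is $O_v(1)$.

Consequently, if $g$ has order $n$ at a point $Q$, there is a bounded family $\gamma$ such that
$$\log|g(P)|_v=-n\lambda_{Q,v}(P)+O_v(1)\quad\text{whenever }\lambda_{Q,v}(P)>\gamma_p. \tag{2}$$
If $\deg Z>0$, then $h\ll\max(1,h_Z)\ll h$.

**Modular functions.** Let $\mathcal F$ be the standard fundamental domain in the upper half-plane, $q=e^{2\pi i\tau}$, and $\Delta=q\prod(1-q^n)^{24}$. Then
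$$q\frac{dj}{dq}=-j\frac{E_6}{E_4},\qquad \Big(q\frac{dj}{dq}\Big)^6=j^4(j-1728)^3\Delta. \tag{3}$$
Both $q$ and $\Delta$ are power series in $1/j$ with integer coefficients. We write $j\Delta=F(1/j)$ with $F\in1+w\mathbb Z[[w]]$. These series converge near $0$ over $\mathbb C$.

We use four cited results.

**(GR)** [GR, Théorème 1.4], together with the comparison of the Faltings height and $h(j)$. Every isogeny point satisfies
$$N(P)\ll(\deg P)^2(h(P)+\log\deg P)^2.$$

**(LF)** A weak form of [PW, Théorème 2.1]; see also [HK]. Let $G$ be a commutative algebraic group over $\overline{\mathbb Q}$ of dimension $g\le3$, with a fixed $\overline{\mathbb Q}$-basis of $\operatorname{Lie}G$. Let $(w_1,\dots,w_g)$ be a fixed logarithm of a point of $G(\overline{\mathbb Q})$. Let $b_1,\dots,b_g$ be algebraic numbers of height at most $B$, with $B\geq1$, in a field of degree at most $D$. If $\Lambda=\sum b_iw_i\neq0$, then $-\log|\Lambda|\ll(DB)^\kappa$.

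**(AS)** [PT]. Let $\tau_1,\dots,\tau_r$ be nonconstant holomorphic maps from a disc to the upper half-plane, with $\Phi_N(j(\tau_a),j(\tau_b))\not\equiv0$ for all $N$ and all $a\neq b$. Then the $4r$ functions $\tau_a,j(\tau_a),j'(\tau_a),j''(\tau_a)$ generate a field of transcendence degree at least $3r+1$ over $\mathbb C$.

**(Ne)** [Ne, Theorem 3]. A nonzero polynomial in $E_4,E_6$ of degree at most $W$ vanishes at $q=0$ to order $O(W^3)$.

## 3. The discriminant ratio of an isogeny

Let $\Delta(E,\omega)$ be the discriminant of a Weierstrass equation for $E$ with invariant differential $\omega$. Thus $\Delta(E,a\omega)=a^{-12}\Delta(E,\omega)$.

Let $\varphi:E_1\to E_2$ be an isogeny of degree $N$ over $\overline{\mathbb Q}$, and put $j_i=j(E_i)$. Define
$$u(\varphi)=\frac{\Delta(E_2,\omega)}{\Delta(E_1,\varphi^*\omega)}.$$
This is a value of a classical modular unit. It is independent of $\omega$, depends only on the isomorphism class of $(E_1,\ker\varphi)$, and commutes with field embeddings.

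The degree of $u(\varphi)$ over $K=\mathbb Q(j_1,j_2)$ is bounded by an absolute constant. Indeed, take models over $K$. The absolute Galois group of $K(E_1[3],E_2[3])$ acts on $\operatorname{Hom}(E_1,E_2)$ through a finite group, and trivially modulo $3$. By Minkowski's lemma it acts trivially.

**Lemma 1.** Write $u=u(\varphi)$. At each place $v$ there is a number $\theta=\theta_v$ as follows.

(a) *Let $v$ be archimedean*, and write $E_i=\mathbb C/(\mathbb Z+\tau_i\mathbb Z)$. There are integers $a,b,c,d$ with $ad-bc=N$ such that
$$\tau_1=\frac{a\tau_2+b}{c\tau_2+d},\qquad \theta=c\tau_2+d,\qquad \frac N\theta=a-c\tau_1,\qquad |\theta|^2=N\frac{\operatorname{Im}\tau_2}{\operatorname{Im}\tau_1},$$
and $u=\theta^{12}\Delta(q_2)/\Delta(q_1)$. If $\tau_1,\tau_2\in\mathcal F$, then $1\le|\theta|\le N$ and $a,b,c,d=O(N)$.

(b) *Let $v$ be finite with $|j_1|_v>1$.* Then $|j_2|_v>1$. There are integers $\theta,\theta'$ with $\theta\theta'=N$ such that the Tate parameters satisfy $q_1^\theta=q_2^{\theta'}$, and $u=\theta^{12}\Delta(q_2)/\Delta(q_1)$.

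(c) *Let $v$ be finite with $|j_1|_v\le1$.* Then $|j_2|_v\le1$, and $|u|_v=|\theta|_v^{12}$ with $|N|_v\le|\theta|_v\le1$.

In all cases, taking $\tau_i\in\mathcal F$ in (a),
$$\log|u|_v=\log^+|j_1|_v-\log^+|j_2|_v+12\log|\theta_v|_v+O_v(1). \tag{4}$$

*Proof.* (a) The isogeny is multiplication by some $\theta$ with $\theta=c\tau_2+d$ and $\theta\tau_1=a\tau_2+b$. This gives the identities.

For $\tau\in\mathcal F$, every nonzero element of $\mathbb Z+\tau\mathbb Z$ has modulus at least $1$. Hence $|\theta|\ge1$ and $|N/\theta|\geq1$. Taking imaginary and real parts gives $a,c,d=O(N)$. The inequality $|\theta|\ge|c|\operatorname{Im}\tau_2$ gives $|c|\operatorname{Im}\tau_1\operatorname{Im}\tau_2\le N$. Therefore $b=\operatorname{Re}(\theta\tau_1-a\tau_2)=O(N)$.

(b) Potential good reduction is invariant under isogeny. An isogeny of Tate curves is induced by $z\mapsto z^\theta$, where $q_1^\theta=q_2^{\theta'}$, and it has degree $\theta\theta'$ [Ta]. It multiplies $dz/z$ by $\theta$.

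(c) Take Néron differentials on models with good reduction. Both discriminants are units, and $\varphi^*\omega_2=\theta\omega_1$ with $\theta$ integral. The dual isogeny shows that $N/\theta$ is integral.

Finally, $|j\Delta|_v=1$ in case (b), while $|\Delta|\max(1,|j|)$ lies between two positive constants on $\mathcal F$. This proves (4). ∎

The archimedean terms $\log|\theta_v|_v$ sum to a number in $[0,\log N]$, and the finite terms sum to a number in $[-\log N,0]$. So (4) gives
$$|h(j_1)-h(j_2)|\le12\log N+O(1),\qquad h(u)\le h(j_1)+12\log N+O(1). \tag{5}$$

## 4. A $p$-adic transcendence measure

We need a quantitative form of a theorem of Bertrand [Be]. The proof combines devices from [BDGP] and [Ne].

**Lemma 2.** Let $p<\infty$, let $j_0\in\mathbb C_p$ be algebraic with $|j_0|>1$, and let $q_0$ be its Tate parameter. If $\alpha\in\mathbb C_p$ is algebraic of degree at most $D$ and height at most $B$, with $B\ge1$, then
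$$-\log|\Delta(q_0)-\alpha|\ll_{p,j_0}(DB)^{10}.$$

*Proof.* Let $W=\lceil c_0(DB)^2\rceil$ with $c_0$ large. The series $\Delta$ and $E_4^3=j\Delta$ have integer coefficients, dominated by those of a constant multiple of $(1-q)^{-12}$. By Siegel's lemma there is a nonzero $A\in\mathbb Z[T_1,T_2]$, of partial degrees at most $W$ and logarithmic height $O(W\log W)$, such that
$$G(q):=A(\Delta,E_4^3)=a_Lq^L+\cdots,\qquad a_L\neq0,\qquad W^2/2\le L\ll W^3.$$
The upper bound for $L$ is (Ne). The integer $a_L$ has logarithmic size $O(W\log W)$, so $-\log|a_L|_p\ll W\log W$.

Choose a prime $n\in[W^2,2W^2]$. Then $|q_0|^n<|a_L|$, and therefore
$$|G(q_0^n)|=|a_L|\,|q_0|^{nL}. \tag{6}$$

Apply Lemma 1(b) to the isogeny $z\mapsto z^n$ between the Tate curves with parameters $q_0$ and $q_0^n$. It shows that $j_n=j(q_0^n)$ and $\xi=\Delta(q_0^n)/\Delta(q_0)$ are algebraic. They are determined by a subgroup of order $n$, so they generate a field of degree $O(n)$. By (5) their heights are $O(\log n)$. Also $|\xi|\le1$ and $|j_n\xi|=|q_0|^{-1}$.

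Suppose that $|\alpha-\Delta(q_0)|<|q_0|\,|G(q_0^n)|$. Then $\xi\alpha$ and $j_n\xi\alpha$ differ from $\Delta(q_0^n)$ and $E_4(q_0^n)^3$ by less than $|G(q_0^n)|$. Hence $A(\xi\alpha,j_n\xi\alpha)$ has the nonzero absolute value (6). It has degree $O(nD)$ and height $O(W(\log W+B))$. Liouville's inequality gives
$$nL\ll nDW(\log W+B).$$
Thus $W\ll D(\log W+B)$, which is false for large $c_0$.

We conclude that $-\log|\alpha-\Delta(q_0)|\ll nL\ll W^5$. ∎

## 5. Proof of Theorem A

**Proposition 3.** Let $(x,y)$ be a non-modular pair of nonconstant functions. Suppose that
$$\operatorname{div}f=m\big((y)_\infty-(x)_\infty\big)$$
for some $m\ge1$ and $f\in k(X)^\times$. Let $P$ be an isogeny point, with an isogeny $\varphi$ of degree $N$. Put
$$\beta=\frac{u(\varphi)^m}{f(P)},\qquad D=[\mathbb Q(\beta):\mathbb Q],\qquad U=D\log3N.$$
Then $h(P)\ll U^\kappa$.

*Proof.* We have $\log|f|_v=m(\log^+|x|_v-\log^+|y|_v)+O_v(1)$. Comparing with (4) gives $\log|\beta|_v=12m\log|\theta_v|_v+O_v(1)$. Hence
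$$h(\beta)\le12m\log N+O(1). \tag{7}$$

Fix a pole $Q\in X(k)$ of $x$ and put $\delta_v=\lambda_{Q,v}(P)$. Then $h(P)\ll1+\sum_v\delta_v$.

Call $v$ *close* if $\delta_v>\gamma_p$, where $\gamma$ is a bounded family large enough for the finitely many local estimates below. The other places contribute $O(1)$. Let $S$ be a fixed finite set, consisting of $\infty$ and some primes, outside which $\gamma_p$ and all the terms $O_v(1)$ vanish. It suffices to prove
$$\delta_v\ll U^\kappa\ \text{ for each close }v\text{ above }S,\qquad\sum_{v\text{ not above }S}\delta_v\ll U. \tag{8}$$

**Case I: $y$ is regular at $Q$.**

Put $j_0=y(Q)$, and enlarge $S$ so that $j_0$ is integral outside $S$. The function $g=x^m/f$ is regular and nonzero at $Q$. Rescale $f$ so that $g(Q)=1$. This changes $D$ by a bounded factor and preserves (7).

At a close finite place, $|x(P)|_v>1$. Hence $|y(P)|_v>1$ by Lemma 1, and so $|j_0|_v>1$. Thus all close places lie above $S$. At each of them, Lemma 1 and (2) give
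$$\beta=\theta^{12m}\Delta(q_2)^m\frac{g(P)}{F(1/x(P))^m}=\theta^{12m}\Delta(q_2)^m\big(1+O(e^{-\delta_v})\big). \tag{9}$$

*Finite places.* Let $q_0$ be the Tate parameter of $j_0$. Since $\Delta$ is an integral power series in $1/j$, we have $|\Delta(q_2)-\Delta(q_0)|_v\ll e^{-\delta_v}$. By (9), some $m$-th root $\alpha$ of $\beta/\theta^{12m}$ satisfies
$$|\alpha-\Delta(q_0)|_v\ll e^{-\delta_v/m}.$$
Here $\theta$ is an integer dividing $N$. So $\alpha$ has degree $O(D)$ and, by (7), height $O(\log3N)$. Lemma 2 gives $\delta_v\ll U^{10}$.

*Archimedean places.* Fix $\tau_0$ with $j(\tau_0)=j_0$, and fix $w_0$ with $(w_0/2\pi)^{12}=\Delta(e^{2\pi i\tau_0})$. The lattice $w_0(\mathbb Z+\tau_0\mathbb Z)$ has discriminant $1$ and algebraic $j$-invariant. It is therefore the period lattice of a Weierstrass curve $E_0$ over $\overline{\mathbb Q}$.

In Lemma 1(a), take $\tau_1\in\mathcal F$ and take $\tau_2$ with $|\tau_2-\tau_0|\ll e^{-\delta_v/3}$. Formula (9) holds for this choice. Since $|\theta|^2\ll N$, we have $c,d=O(\sqrt N)$. Also
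$$\theta=(c\tau_0+d)\big(1+O(e^{-\delta_v/3})\big).$$
By (9), some $12m$-th root $\alpha$ of $\beta$ satisfies
$$\Lambda:=2\pi\alpha-cw_0\tau_0-dw_0=O\big(\sqrt N\,e^{-\delta_v/3}\big).$$
By Schneider's theorem [Sch], a nonzero period of $E_0$ divided by $\pi$ is transcendental. Hence $\Lambda\ne0$.

Apply (LF) to the logarithm $(2\pi i,w_0\tau_0,w_0)$ of the identity of $\mathbb G_m\times E_0^2$. The coefficients have degree $O(D)$ and height $O(\log 3N)$. We obtain $\delta_v\ll U^\kappa$, which proves (8) in Case I.

**Case II: $y$ has a pole at $Q$.**

Let $e_1,e_2$ be the pole orders of $x,y$ at $Q$. Put $g=(x/y)^m/f$, and rescale $f$ so that $g(Q)=1$. In the completed local ring at $Q$, consider
$$R=g\cdot\Big(\frac{F(1/y)}{F(1/x)}\Big)^m=\frac1f\Big(\frac{\Delta(q_2)}{\Delta(q_1)}\Big)^m,\qquad R(Q)=1.$$
At a close place, $R$ converges at $P$ to a value $R_v$, and Lemma 1 gives
$$\beta=\theta_v^{12m}R_v. \tag{10}$$

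We claim that $R\ne1$. Otherwise, on a complex disc near $Q$, formula (3) makes $j(\tau_2)$ and $j'(\tau_2)$ algebraic over $\mathbb C(j(\tau_1),j'(\tau_1))$. The eight functions in (AS) would then have transcendence degree at most $6$, a contradiction.

Let $s\geq1$ be the order of $R-1$ at $Q$. Truncating $F$ modulo $w^{s+1}$ turns $R$ into a rational function $R_0$, and $R_0-1$ also has order $s$. At close places,
$$|R_v-R_0(P)|_v\le e^{-(s+1)\delta_v+O_v(1)}.$$
Applying (2) to $R_0-1$, we find that at close places
$$R_v\ne1,\qquad\log|R_v-1|_v=-s\delta_v+O_v(1). \tag{11}$$

*Places not above $S$.* At a close place of this kind, $\log|q_i|_v=-e_i\delta_v$ exactly. Lemma 1(b) gives $\theta e_1=\theta'e_2$, so $\theta^2=Ne_2/e_1$. By (10), all these $R_v$ are images of the single algebraic number
$$\beta_1=\beta\,(Ne_2/e_1)^{-6m}.$$
If such a place exists, then $\beta_1\neq1$, and (11) gives
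$$\sum_{v\text{ not above }S}\delta_v\le h(\beta_1-1)\ll\log3N.$$

*Places above $S$ with $\theta\in\mathbb Z$.* These are the finite places and, with $\tau_1,\tau_2\in\mathcal F$, the archimedean places with $c=0$. Here $R_v=\beta/\theta^{12m}$ has degree $O(D)$ and height $O(\log3N)$. Liouville's inequality and (11) give $\delta_v\ll U$.

*Archimedean places with $c\ne0$.* We may assume that $\delta_v$ exceeds a large multiple of $\log3N$. Let $\zeta$ be the value of $x^{e_2}/y^{e_1}$ at $Q$, a nonzero algebraic number, and fix $\log\zeta$. Define holomorphic germs $r$ and $\ell$ at $Q$ by
$$r^{12m}=R,\quad r(Q)=1,\qquad q_2^{e_1}/q_1^{e_2}=\zeta e^{\ell},\quad\ell(Q)=0.$$
In the formulas below they are evaluated at $P$. By (10), $\alpha=\theta r$ is a $12m$-th root of $\beta$.

The real parts of the $\tau_i$ are bounded, so for some integer $n=O(1)$,
$$2\pi i(e_1\tau_2-e_2\tau_1-n)=\log\zeta+\ell.$$
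Multiply by $c$, and substitute $c\tau_2=\theta-d$ and $c\tau_1=a-N/\theta$. It follows that the linear form
$$\Lambda=2\pi i\Big(e_1\alpha+\frac{e_2N}\alpha-e_1d-e_2a-cn\Big)-c\log\zeta$$
satisfies
$$\Lambda=c\big(\ell+2\pi i(r-1)\Xi\big),\qquad\text{where }\ \Xi=\frac1c\Big(e_1\theta-\frac{e_2N}{\theta r}\Big).$$
In particular $|\Lambda|\ll Ne^{-\delta_v}$. The coefficients of $\Lambda$ have degree $O(D)$ and height $O(\log3N)$. If $\Lambda\neq0$, then (LF) for $\mathbb G_m^2$ gives $\delta_v\ll U^\kappa$.

Suppose that $\Lambda=0$. We have $|\Xi|\ll N$ and
$$\operatorname{Im}\Xi=e_1\operatorname{Im}\tau_2+e_2\operatorname{Im}\tau_1+O(Ne^{-\delta_v})\gg\delta_v.$$
So the fixed meromorphic germ $\ell/(r-1)$ satisfies
$$\delta_v\ll\Big|\frac{\ell}{r-1}(P)\Big|\ll N.$$
If this germ is holomorphic at $Q$, then $\delta_v\ll1$. If it has a pole, then $e^{\delta_v}\ll N$. This proves (8) in Case II. ∎

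**Proof of Theorem A.** Put $N=N(P)$. If $x$ and $y$ are both constant, there are no isogeny points.

If $\deg x\neq\deg y$, then $h(x(P))-h(y(P))$ is a height attached to a divisor of nonzero degree. So (5) gives $h(P)\ll\log3N$, which is Habegger's argument.

In the remaining case, $(x)_\infty-(y)_\infty$ is torsion. Proposition 3 applies, and $D\ll\deg P$ by §3.

Thus in all cases $h(P)\ll(\deg P\cdot\log3N)^\kappa$. By (GR), $\log3N\ll\log(3h(P)\deg P)$. Absorbing the logarithm gives $h(P)\ll(\deg P)^{\kappa}$ for a larger $\kappa$. A second application of (GR) bounds $N$. ∎

## 6. Proof of Theorem B

We follow the Pila–Zannier strategy, as in [HP1]. Let $C$ be as in the Conjecture, defined over $k$.

**Proposition 4.** Let $\{i_1,i_2\}\ne\{i_3,i_4\}$ be two pairs of indices. Let $\mathcal S$ be the set of points of $C$ that have no singular modulus as a coordinate and satisfy
$$\Phi_M(x_{i_1},x_{i_2})=\Phi_N(x_{i_3},x_{i_4})=0$$
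for some $M,N$. If $h(P)\ll(\deg P)^\kappa$ on $\mathcal S$, then $\mathcal S$ is finite.

*Proof.* Without complex multiplication, $M$ and $N$ are the minimal isogeny degrees. So (GR) gives $M,N\ll(\deg P)^\kappa$. Each pair $(M,N)$ accounts for finitely many points. Hence, if $\mathcal S$ is infinite, $\deg P$ is unbounded on it.

The set
$$\mathcal Z=\{(g,g',\tau)\in\mathrm{GL}_2^+(\mathbb R)^2\times\mathcal F^n:\ j(\tau)\in C,\ \tau_{i_1}=g\tau_{i_2},\ \tau_{i_3}=g'\tau_{i_4}\}$$
is definable in $\mathbb R_{\rm an,exp}$ by [PS]. By Lemma 1(a), the conjugates of $P$ over $k$ give $\gg\deg P$ points of $\mathcal Z$ with distinct $\tau$. Their matrices $g,g'$ have integer entries of size $O((\deg P)^\kappa)$.

We use the counting theorem [HP2, Corollary 7.2]. For every $\varepsilon>0$ it provides a constant $c_\varepsilon$ with the following property. If more than $c_\varepsilon T^\varepsilon$ values of $\tau$ occur with rational $(g,g')$ of height at most $T$, then $\mathcal Z$ contains a definable path along which $(g,g')$ is semialgebraic and $\tau$ is nonconstant.

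Taking $\varepsilon$ small and $\deg P$ large, we obtain such a path, with parameter $t$. After shrinking it, we may assume that it is real analytic and maps into a disc in $C$ on which the $\tau_i$ are holomorphic.

Let $I\subset\{i_1,\dots,i_4\}$ index the coordinates that are nonconstant on $C$. Form a graph on $I\cup\{*\}$ whose edges are our two pairs, with all constant coordinates identified to $*$. A loop or a double edge would make two constant coordinates isogenous, which would put $C$ in a proper special subvariety. So the graph is a forest with two edges, and it has $|I|-2$ components not containing $*$.

Along the path, the entries of $g$ and $g'$ are algebraic over $\mathbb C(t)$. Hence the $\tau_i$ with $i\in I$ generate a field of transcendence degree at most $(|I|-2)+1$ over $\mathbb C$. They therefore satisfy a polynomial relation on the path, and so on the whole disc.

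The functions $j(\tau_i)$, $i\in I$, generate a field of transcendence degree $1$. So the field in (AS) has transcendence degree at most
$$(|I|-1)+1+2|I|=3|I|,$$
a contradiction. ∎

**Proof of Theorem B.** By [HP1, Theorem 2], it suffices to consider points with no singular modulus as a coordinate. If such a point lies on a special subvariety of codimension at least $2$, it satisfies isogeny relations for two distinct pairs of indices.

Both pairs are non-modular, and by hypothesis one of them is not exceptional. Theorem A for that pair supplies the height bound in Proposition 4. There are finitely many choices of pairs, so the Conjecture holds for $C$.

In cases 1 and 2 of the theorem, every divisor of degree zero defined over $k$ is torsion. So no pair is exceptional. ∎

## 7. Proof of Theorem C

For a number field $K$ with different $\mathfrak d$, put
$$d_K=\frac{\log|\operatorname{disc}K|}{[K:\mathbb Q]}=\sum_{v\text{ finite}}-\log|\mathfrak d|_v.$$
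For $b\in K\setminus\{0,1\}$, put $\operatorname{rad}_K(b)=[K:\mathbb Q]^{-1}\sum\log\mathrm N\mathfrak p$, summed over the primes at which $b$ reduces to $0$, $1$ or $\infty$.

**Uniform $abc$ conjecture** [GS]. For each $\varepsilon>0$ there is a constant $c_\varepsilon$ such that, for all $K$ and $b$,
$$h(b)\le(1+\varepsilon)(d_K+\operatorname{rad}_K(b))+c_\varepsilon.$$

As in the work of Granville and Stark [GS] on CM points, we show that the field of an isogeny point has too small a discriminant for its height. Here the reason is that ramification forces $X$ to be tangent to the modular correspondence modulo $p$.

By §5 we may assume that $x$ and $y$ are nonconstant. Let $P$ be an isogeny point, with an isogeny $\varphi$ of degree $N=N(P)$.

**Step 1: a differential measuring tangency.** Let $A$ be the elliptic curve $\gamma_3^2=\gamma_2^3-1728$, with the function $j=\gamma_2^3$ and the invariant differential
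$$\eta=\frac{3\,d\gamma_2}{\gamma_3}=\frac{dj}{\gamma_2^2\gamma_3}.$$
Over $\mathbb Z[1/6]$, its affine part classifies pairs $(E,\omega)$ with $\Delta(E,\omega)=1$, through $(c_4,c_6)=(\gamma_2,-\gamma_3)$.

Suppose that $E=\mathbb G_m/q^{\mathbb Z}$ over $\mathbb C$ or $\mathbb C_p$, and write $\omega^2=\rho\,(dz/z)^2$. Then $\gamma_2=E_4/\rho^2$ and $\gamma_3=E_6/\rho^3$. By (3),
$$\rho^6=\Delta(q),\qquad\eta=-\rho\,dq/q. \tag{12}$$

Along any family of isogenies of degree $N$ in characteristic zero, with $\varphi^*\omega_2=\mu\omega_1$, the two pullbacks of $\eta$ satisfy
$$\eta^{(2)}=(\mu^2/N)\,\eta^{(1)}. \tag{13}$$
This is an identity on the moduli curve of such isogenies, so it can be checked over $\mathbb C$. There it follows from (12), from $\mu^2\rho_1=\theta^2\rho_2$, and from $d\tau_1=N\theta^{-2}d\tau_2$.

After replacing $X$ by a finite cover, $x$ and $y$ lift to maps $\pi_1,\pi_2:X\to A$. Put $\eta_i=\pi_i^*\eta$ and $K=k(P)$. Let $Z$ be the reduced divisor of all poles of $x$ and $y$, which we may assume are $k$-rational. The isogeny at $P$ has a multiplier $\mu$ with $\mu^{12}=u(\varphi)$. Define
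$$T=\eta_2(P)-(\mu^2/N)\,\eta_1(P)\in\Omega_X(Z)|_P\otimes\overline{\mathbb Q}.$$

**Step 2: the case $T=0$.** Put $f=(\eta_2/\eta_1)^6$. Apart from finitely many $P$, we have $f(P)=u(\varphi)/N^6$. Let $Z_0=\operatorname{div}f-(y)_\infty+(x)_\infty$. By (4),
$$\sum_v|\lambda_{Z_0,v}(P)|\ll\log3N.$$
If $Z_0\ne0$, then $\lambda_{Q,v}\le|\lambda_{Z_0,v}|+O_v(1)$ for any $Q$ in its support, so $h(P)\ll\log3N$. If $Z_0=0$, Proposition 3 applies with $\beta=N^6$ and $D=1$, and gives $h(P)\ll(\log3N)^\kappa$.

From now on we assume $T\ne0$.

**Step 3: local bounds.** Fix a finite set $S\supset\{2,3,\infty\}$ outside which $k$ is unramified and $X,Z,\pi_1,\pi_2$ have good reduction. Give $\Omega_X(Z)$ an adelic metric induced by this model outside $S$.

As a section of $\Omega_X(Z)$, the form $\eta_1$ vanishes along $\frac16(x)_\infty$. Likewise $\eta_2$ vanishes along $\frac16(y)_\infty$. Together with (4), this gives at every place
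$$-\log\|T\|_v\ge\tfrac16\log^+|y(P)|_v-\big|\log|N|_v\big|+O_v(1). \tag{14}$$

Now let $v$ lie above $p\notin S$ with $p\nmid N$, and let $\mathfrak p$ be the corresponding prime of $K$. Put $\epsilon_v=1$ if $P$ reduces into $Z$, and $\epsilon_v=0$ otherwise. We claim that
$$-\log\|T\|_v\ge\tfrac16\log^+|y(P)|_v-\log|\mathfrak d|_v-\epsilon_v\log|\mathfrak p|_v. \tag{15}$$

Let $\mathcal O$ be the Witt ring of $\overline{\mathbb F}_p$. Write the completed local ring of the model at the reduction of $P$ as $\mathcal O[[t]]$, and put $t_0=t(P)$. If $G\in\mathcal O[[t]]$ vanishes at $t_0$, then the minimal polynomial of $t_0$ divides $G$. Since $t_0$ generates the field of $P$ over $\mathcal O[1/p]$, this gives
$$|G'(t_0)|_v\le|\mathfrak d|_v. \tag{16}$$

*Suppose $\epsilon_v=0$.* The kernel of the reduction of $\varphi$ is étale. It therefore lifts uniquely to a subgroup of the first family over $\mathcal O[[t]]$. The quotient carries a unique differential of discriminant $1$ that lifts the reduction of $\omega_2$. This defines a map $\psi:\operatorname{Spec}\mathcal O[[t]]\to A$, and uniqueness gives $\psi(P)=\pi_2(P)$.

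Let $s$ be a local coordinate on $A$ at the reduction of $\pi_2(P)$, and put $G=s\circ\pi_2-s\circ\psi$. Then $G(t_0)=0$. By (13), $dG(P)$ is a unit multiple of $T$. So (16) gives (15).

*Suppose $\epsilon_v=1$.* By Lemma 1, $P$ reduces to a common pole of $x$ and $y$. Choose $t$ to vanish at that pole. Then each $q_i$ is $t^{e_i}$ times a unit of $\mathcal O[[t]]$, and Lemma 1(b) gives $\theta e_1=\theta'e_2$. Hence
$$G=q_2^{\theta'}q_1^{-\theta}-1$$
lies in $\mathcal O[[t]]$ and vanishes at $t_0$. From (12) and $\mu^2\rho_1=\theta^2\rho_2$ we get $T=-(\rho_2/\theta')\,dG(P)$. Therefore
$$\|T\|_v=|y(P)|_v^{-1/6}\,|t_0G'(t_0)|_v.$$
Since $|t_0|_v\le|\mathfrak p|_v$, (16) again gives (15).

**Step 4: summation.** Define $\operatorname{rad}_Z(P)$ like $\operatorname{rad}_K$, using the primes outside $S$ at which $P$ reduces into $Z$.

The point $P$ is a zero of the nonzero function $\Phi_N(x,y)$, so $[K:\mathbb Q]\ll N^2$. By the standard bound for the different, each prime $p$ contributes at most $2\log p+\log[K:\mathbb Q]$ to $d_K+\operatorname{rad}_Z(P)$. The primes in $S$ or dividing $N$ therefore contribute $O((\log3N)^2)$. Summing (14) at those primes and at infinity, and (15) elsewhere, we get
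$$h_{\Omega_X(Z)}(P)\ge\tfrac16h(y(P))+d_K+\operatorname{rad}_Z(P)-O((\log3N)^2). \tag{17}$$

Following Elkies [El], choose a Belyi map $b:X\to\mathbb P^1$ such that the reduced divisor $Z'=b^{-1}\{0,1,\infty\}$ contains $Z$. Then $\Omega_X(Z')\cong b^*\mathcal O_{\mathbb P^1}(1)$. For $P\notin Z'$ we also have
$$\operatorname{rad}_K(b(P))\le\operatorname{rad}_Z(P)+h_{Z'-Z}(P)+O(1).$$
So the $abc$ conjecture for $b(P)$ gives
$$h_{\Omega_X(Z)}(P)\le d_K+\operatorname{rad}_Z(P)+\varepsilon h(b(P))+O_\varepsilon(1). \tag{18}$$

For small $\varepsilon$, (17) and (18) yield $h(P)\ll(\log3N)^2$. Together with Step 2, this proves the height bound in Theorem C.

By (GR), it follows that $h(P)\ll(\deg P)^\kappa$ for every non-modular pair. The proof of Theorem B then applies to every curve. ∎
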